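# The generic Torelli theorem for hypersurfaces of Calabi–Yau type

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $X\subset\mathbb P^{N-1}$ be a smooth hypersurface of degree $d$, where $d\mid N$ and $N(d-2)\ge 4d$. We prove that $X$ is determined by its infinitesimal variation of Hodge structure, and that a very general $X$ is determined by its rational Hodge structure. This completes the generic Torelli theorem for Calabi–Yau hypersurfaces in projective space, and for all hypersurfaces of degree at least four. The only case of the generic Torelli problem for projective hypersurfaces that remains open is the cubic sevenfold.

## 1. Introduction

We work over $\mathbb C$, with $d\ge3$ and $N\ge4$. The generic Torelli problem asks whether a very general hypersurface of degree $d$ in $\mathbb P^{N-1}$ is determined, among all smooth ones, by the polarized Hodge structure on its primitive cohomology. The answer is negative for cubic surfaces.

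### Previous results

- **The case $d\nmid N$** is settled. Donagi [D] proved generic Torelli apart from cubic surfaces, a series of sextics and a series of quartics. Cox and Green [CoG] treated the sextics. Voisin [V3] treated the quartics in large dimension, and Lin and Zhang [LZ] treated them in all dimensions.
- **The case $d\mid N$** includes all Calabi–Yau hypersurfaces. Here generic Torelli is known for quartic surfaces [PS], cubic fourfolds [V1] and quintic threefolds [V2]. Voisin [V3] proved it for sufficiently large $d$, using higher-order variations of Hodge structure. She concludes that at most finitely many pairs $(d,N)$ are exceptional, but does not list them. Lin and Zhang [LZ, Question 1.6] record the low degrees as open, naming quartic sixfolds and cubic sevenfolds as examples.

The obstacle is algebraic. Let $W$ be the space of linear forms and $S=\operatorname{Sym}W$. Let $f\in S_d$ define a smooth hypersurface $X_f$, with Jacobian ideal $J$ and Jacobian ring $R=S/J$. The socle degree of $R$ is
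$$\sigma=N(d-2).$$
When $d\mid N$, the infinitesimal variation of Hodge structure sees only the subring $\bigoplus_jR_{jd}$. Voisin [V3, §1.2] expected this subring to determine its presentation as a quotient of $\bigoplus_jS_{jd}$. She left this open, even for generic $f$ and large $d$, except for the quintic threefold.

### New results

Let $f'$ define a second smooth hypersurface with the same $d$ and $N$, and with associated objects $W',S',J',R'$.

**Theorem A.** *Assume $\sigma\ge3d+3$. Let $\varphi:R'_{jd}\to R_{jd}$, $j=1,2,3$, be linear isomorphisms compatible with multiplication. Then $\varphi$ is induced by a linear isomorphism $g:W'\to W$ with $g(J')=J$. In particular, $X_f$ and $X_{f'}$ are projectively equivalent.*

No genericity is assumed.

**Theorem B.** *Assume $d\mid N$ and $(d,N)\notin\{(3,6),(3,9),(4,4),(5,5)\}$.*

1. *Every smooth hypersurface of degree $d$ in $\mathbb P^{N-1}$ is determined, up to projective equivalence, by its infinitesimal variation of Hodge structure.*
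2. *If $X$ is very general, $X'$ is smooth, and $H^{N-2}_{\rm prim}(X,\mathbb Q)\cong H^{N-2}_{\rm prim}(X',\mathbb Q)$ as Hodge structures, then $X$ and $X'$ are projectively equivalent.*

**Corollary C.**

1. *Generic Torelli for polarized integral Hodge structures holds for all $(d,N)$, except for cubic surfaces and possibly cubic sevenfolds. In particular it holds for Calabi–Yau hypersurfaces of every dimension.*
2. *Let $d<N$ and $(d,N)\ne(3,6),(3,9)$. Two smooth hypersurfaces of degree $d$ in $\mathbb P^{N-1}$ with Fourier–Mukai equivalent Kuznetsov components are projectively equivalent.*

Thus [LZ, Question 1.6] has a positive answer in every case other than the cubic sevenfold. There $\sigma=3d$, our method does not apply, and we make no claim.

### The method

Our setting has a parallel in the approach to periods of Lian and Yau [LY, §§2, 7, 8]. They pass to a principal bundle over the ambient space and use its Euler sequence. They then obtain a *tautological system* of differential equations from the ideal of the embedded ambient space and from its symmetries.

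For $\mathbb P^{N-1}$, the symbols of this system at $f$ are the Veronese quadrics and the elements of $J_d$. They present the ring $\bigoplus R_{jd}$. So Hodge theory sees the principal bundle $\mathcal O(-d)^\times$, and we have to recover its cover $\mathcal O(-1)^\times$. By the Euler sequence, the cotangent bundle of $\mathcal O(-d)^\times$ descends to $W\otimes\mathcal O(-1)$, so it remembers the cover.

We work over the Artinian ring $R$. In §3 we show that the normal module of the ideal of symbols is intrinsic in low degrees. This expresses the differentials of the primed coordinates as twisted sections of an unprimed module. In §§4–5 we show how to multiply such sections. The product of $d$ of them gives an element of $W^{\otimes d}$. In §6 a symmetry argument splits a linear factor off this tensor, which produces $g$.

Throughout §§2–6 we assume $\sigma\ge3d+3$.

## 2. Koszul lemmas

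Modules are finitely generated and graded, with $Q(a)_w=Q_{a+w}$. Module maps have degree zero unless stated otherwise. The symbol $\sum_{\rm cyc}$ denotes the sum over cyclic permutations of $x,y,z$. Everything in this section also applies to $R'$.

Two factorizations of a monomial into factors of prescribed degrees are connected by exchanges of variables. Hence, for $a,b\ge1$,
$$\ker(S_a\otimes S_b\to S_{a+b})\ \text{ is spanned by the elements }\ xm\otimes yn-ym\otimes xn\quad(x,y\in W).\tag{2.1}$$

For an $S$-module $Q$, let $H^i(Q)_w$ be the cohomology of the Koszul complex
$$\operatorname{Hom}(\Lambda^{i-1}W,Q_{w-1})\xrightarrow{\partial}\operatorname{Hom}(\Lambda^iW,Q_w)\xrightarrow{\partial}\operatorname{Hom}(\Lambda^{i+1}W,Q_{w+1}).$$
Thus $H^0(Q)$ is the socle, and $H^i(Q)_w\cong\operatorname{Tor}^S_{N-i}(Q,\mathbb C)_{w+N-i}$. Since $J$ is generated by a regular sequence of $N$ forms of degree $d-1$,
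$$H^i(R)_w=0\quad\text{for }w\ne\sigma-i(d-2).\tag{2.2}$$
For $i=0,1,2,3$, the exceptional degree is at least $3d+3$, $2d+5$, $d+7$, $9$ respectively.

We use the following observation constantly.

**Cancellation.** If $Q$ has no socle in degrees $<w+e$, and $q\in Q_w$ satisfies $S_eq=0$, then $q=0$.

For a linear map $D:S_e\to Q_w$ with $e\ge1$, put
$$(\nabla D)_{xy}(m)=xD(ym)-yD(xm)\qquad(x,y\in W,\ m\in S_{e-1}).$$

**Lemma 2.1.** *Suppose $H^0(Q)_v=H^1(Q)_v=0$ for $v\le w$. If $\nabla D=0$, then $D$ is multiplication by a unique element of $Q_{w-e}$.*

*Proof.* For each $m$, the map $y\mapsto D(ym)$ is a 1-cocycle. So $D(ym)=yD_1(m)$ for a unique $D_1(m)\in Q_{w-1}$. If $e\ge2$, then $xD_1(yn)=D(xyn)=yD_1(xn)$, and we conclude by induction on $e$. ∎

Every $\theta=\nabla D$ satisfies
$$\text{(i)}\ \ \sum_{\rm cyc}z\,\theta_{xy}(m)=0\quad(m\in S_{e-1}),\qquad \text{(ii)}\ \ \sum_{\rm cyc}\theta_{xy}(zn)=0\quad(n\in S_{e-2}).\tag{2.3}$$

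Part (a) of the next lemma is a case of the symmetrizer lemma of Donagi and Green [D, DG].

**Lemma 2.2.**

(a) *If $D:S_{d-1}\to R_w$, with $w\le2d+1$, satisfies $cD(c')=c'D(c)$ for all $c,c'$, then $D$ is multiplication by a unique element of $R_{w-d+1}$.*

(b) *If $\theta:\Lambda^2W\otimes S_{e-1}\to R_w$, with $e\ge1$ and $w\le d+2$, satisfies (2.3), then $\theta=\nabla D$ for some $D:S_e\to R_{w-1}$.*

(c) *If $\kappa:\Lambda^2S_{d-1}\to R_{2d}$ satisfies*
$$c''\kappa(c,c')+c\,\kappa(c',c'')+c'\kappa(c'',c)=0,$$
*then $\kappa(c,c')=c\,\theta(c')-c'\theta(c)$ for some $\theta:S_{d-1}\to R_{d+1}$.*

*Proof.* (a) We have $c(\nabla D)_{xy}(m)=xymD(c)-yxmD(c)=0$. Since $w+d\le\sigma$, cancellation gives $\nabla D=0$. Apply Lemma 2.1.

(b) By (i) and (2.2), we can write $\theta_{xy}(m)=xB_y(m)-yB_x(m)$ with $B:W\otimes S_{e-1}\to R_{w-1}$. This settles the case $e=1$.

For $e\ge2$, put $\theta^1_{xy}(n)=B_x(yn)-B_y(xn)$. Condition (ii) for $\theta$ is condition (i) for $\theta^1$, and (ii) holds identically for $\theta^1$. By induction, $\theta^1=\nabla D^1$. Replace $B_x(m)$ by $B_x(m)-xD^1(m)$. This leaves $\theta$ unchanged and makes $\theta^1$ zero. By (2.1), we then have $B_x(m)=D(xm)$ for a linear map $D$.

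(c) Put $\beta(c)=\nabla\kappa(\,\cdot\,,c)$, which has values in $R_{2d+1}$. The hypothesis gives
$$c'\kappa(ym,c)-c\,\kappa(ym,c')=-ym\,\kappa(c,c'),$$
and hence $c'\beta(c)=c\beta(c')$. By (a), $\beta(c)=c\eta$, where $\eta$ has values in $R_{d+2}$. Each $\beta(c)$ satisfies (2.3), so $\eta$ does by cancellation. By (b), $\eta=\nabla\theta_1$.

Lemma 2.1, applied to $\kappa(\,\cdot\,,c')-c'\theta_1$, now gives $\kappa(c,c')=c'\theta_1(c)+c\,\theta_2(c')$ with $\theta_2$ linear. Since $\kappa$ is alternating, $\theta=(\theta_2-\theta_1)/2$ works. ∎

## 3. The normal module

From now on we use $\varphi$ to identify $R'_{jd}$ with $R_{jd}$ for $j=1,2,3$, and we call this space $A_j$. A bar denotes the class in $A_1$. In particular, $S'_d$ acts on every $R$-module through $A_1$. The composite of the actions of $b_1,b_2\in S'_d$ depends only on $b_1b_2\in S'_{2d}$.

Let $G=S_d\times_{A_1}S'_d$, with projections $p,p'$. Put $\mathfrak a_i=\ker(\operatorname{Sym}^iG\to A_i)$. For $j=1,2$, let $\mathcal N_j$ be the space of pairs of linear maps
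$$\kappa_1:\mathfrak a_1\to A_j,\qquad\kappa_2:\mathfrak a_2\to A_{j+1}$$
such that $\kappa_2(\gamma q)=\bar\gamma\kappa_1(q)$ for $\gamma\in G$ and $q\in\mathfrak a_1$. For $j=1$ we also require
$$\sum_l\bar\gamma_l\,\kappa_2(q_l)=0\quad\text{whenever}\quad\sum_l\gamma_lq_l=0\text{ in }\operatorname{Sym}^3G\qquad(\gamma_l\in G,\ q_l\in\mathfrak a_2).\tag{3.1}$$
These spaces and the multiplication $A_1\otimes\mathcal N_1\to\mathcal N_2$ are defined symmetrically in $f$ and $f'$. We now compute them using $f$.

Put $U=(J_{d-1})^*$. Since $J/J^2$ is free over $R$, an element $\omega\in U\otimes R$ is the same as an $S$-linear map $J\to R$. We view $v\in W^*\otimes R$ as a derivation $S\to R$, and $\delta\in G^*\otimes R$ as a derivation $\operatorname{Sym}G\to R$. Define
$$K_1=W^*\otimes R(1-d),\qquad M=\operatorname{coker}\big(K_1\to (U\otimes R(-1))\oplus (G^*\otimes R)\big),$$
where the map is $v\mapsto(v|_J,\ v\circ p)$. The formula $(\omega,\delta)\mapsto\delta-\omega\circ p$ defines maps $M_{jd}\to\mathcal N_j$ that commute with multiplication by $A_1$.

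The following is a truncated analogue of the rigidity of quotient singularities [S].

**Proposition 3.1.** *The map $M_d\to\mathcal N_1$ is bijective, and $M_{2d}\to\mathcal N_2$ is injective.*

*Proof.* Fix a linear section $b\mapsto[b]$ of $p$. For $x,y\in W$ and $c,c'\in S_{d-1}$, put
$$q_{xy}(c,c')=[xc][yc']-[yc][xc'].$$
We have $\mathfrak a_1=\ker p\oplus[J_d]$. By (2.1), $\mathfrak a_2$ is spanned by $G\mathfrak a_1$ and these quadrics. For a linear map $D:S_d\to R_{jd}$, the derivation $\delta=D\circ p$ satisfies
$$\delta(q_{xy}(c,c'))=c\,(\nabla D)_{xy}(c')-c'(\nabla D)_{xy}(c).\tag{3.2}$$

*Injectivity.* Suppose $(\omega,\delta)$ maps to zero in $\mathcal N_j$. Then $\delta$ vanishes on $\ker p$, so $\delta=D\circ p$. It also vanishes on the quadrics. By (3.2) and Lemma 2.2(a),
$$(\nabla D)_{xy}(c)=c\,u_{xy},\qquad u:\Lambda^2W\to R_{(j-1)d+2}.$$
By (2.3) and cancellation, $\partial u=0$. By (2.2), $u_{xy}=xv(y)-yv(x)$ for a derivation $v$.

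Then $\nabla(D-v|_{S_d})=0$, so $D-v|_{S_d}$ is multiplication by an element $r$ of $R$. After adding $r/d$ times the Euler derivation to $v$, we have $D=v|_{S_d}$. Subtracting the image of $v$, we may assume $\delta=0$. Now $\omega(J_d)=0$, so $\omega=0$ by cancellation.

*Surjectivity.* Let $\kappa\in\mathcal N_1$. After subtracting a suitable $\delta$, we may assume that $\kappa_1$ vanishes on $\ker p$. Put $\kappa_{xy}(c,c')=\kappa_2(q_{xy}(c,c'))$ and
$$\chi_{xy}=c''\kappa_{xy}(c,c')+c\,\kappa_{xy}(c',c'')+c'\kappa_{xy}(c'',c)\in R_{3d-1}.$$
Consider the $3\times3$ determinant with entries $[xc]$, with rows indexed by $x,y,z$ and columns by $c,c',c''$. Expand it along row $z$ and along row $x$. Then (3.1) gives $z\chi_{xy}=-x\chi_{zy}$.

So, for $z'\in W$, the expression $z'z\chi_{xy}$ is symmetric in $z',z$ and alternating in $z,x$. It is therefore zero. Since $3d+1\le\sigma$, cancellation gives $\chi_{xy}=0$. By Lemma 2.2(c), applied on a basis of $\Lambda^2W$,
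$$\kappa_{xy}(c,c')=c\,\theta_{xy}(c')-c'\theta_{xy}(c),\qquad\theta:\Lambda^2W\otimes S_{d-1}\to R_{d+1}.\tag{3.3}$$

For $m\in S_{d-2}$ we have the identity $\sum_{\rm cyc}q_{xy}(zm,c)=0$. Therefore
$$m\,\Theta(c)=c\sum_{\rm cyc}\theta_{xy}(zm),\qquad\text{where }\ \Theta(c)=\sum_{\rm cyc}z\,\theta_{xy}(c).$$
Cancellation gives $c'\Theta(c)=c\,\Theta(c')$. By Lemma 2.2(a) and cancellation again, there is $u:\Lambda^3W\to R_3$ with
$$\Theta(c)=c\,u_{xyz},\qquad\sum_{\rm cyc}\theta_{xy}(zm)=m\,u_{xyz}.$$
Since $cu=\partial(\theta(c))$, we have $\partial u=0$. By (2.2), $u=\partial u'$ for some $u':\Lambda^2W\to R_2$.

Replace $\theta(c)$ by $\theta(c)-cu'$. This preserves (3.3), and now $\theta$ satisfies (2.3). By Lemma 2.2(b), $\theta=\nabla D$. In view of (3.2), after subtracting $D\circ p$ we may assume that $\kappa_2$ vanishes on all the quadrics.

For $c'\in J_{d-1}$ this vanishing says that $c\,(x\kappa_1[yc']-y\kappa_1[xc'])=0$ for all $c$. By cancellation and Lemma 2.1, $\kappa_1[yc']=y\,\omega(c')$ for some $\omega\in U\otimes R_{d-1}$. Then $\kappa=\omega\circ p$ on $\mathfrak a_1$ and on the quadrics, and hence on $\mathfrak a_2$. ∎

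Let
$$F=\operatorname{coker}\big(K_1\to U\otimes R(-1)\big)$$
be the quotient of $M$ by the image of $G^*\otimes R$. It is the cokernel of the Hessian of $f$, so it is isomorphic to the module of differentials of $R$. Its relations have degree $d-1\ge2$. Hence its tensor powers over $R$ satisfy
$$(F^{\otimes k})_k=U^{\otimes k}.\tag{3.4}$$

**Definition.** Let $1\le k\le d$. A *$k$-section* of an $R$-module $Q$ is a linear map $s:S'_{d-k}\to Q_d$ such that
$$S'_d\otimes S'_{d-k}\to Q_{2d},\qquad b\otimes c\mapsto b\,s(c)$$
factors through $S'_{2d-k}$. We extend $s$ to $S'_{2d-k}$ by $s(bc)=b\,s(c)$.

A $d$-section is just an element of $Q_d$. Every $b\in S'_k$ defines a $k$-section $c\mapsto\overline{bc}$ of $R$, which we also denote by $b$.

**Proposition 3.2.** *There are an $R$-linear map $\varepsilon:F\to R$ that is bijective from $U$ to $W$, and $1$-sections $\lambda_x$ of $M$ depending linearly on $x\in W'$, such that the image of $\lambda_x$ under $M\to F\xrightarrow{\varepsilon}R$ is the section $x$.*

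*Proof.* Let $M',F',U'$ be defined using $f'$. Proposition 3.1 identifies both $M_d$ and $M'_d$ with $\mathcal N_1$. It identifies both $M_{2d}$ and $M'_{2d}$ with $A_1\mathcal N_1\subset\mathcal N_2$. The resulting isomorphisms $\psi:M'_{jd}\to M_{jd}$ commute with $A_1$ and match the images of $G^*\otimes A_j$. So they induce isomorphisms $F'_{jd}\cong F_{jd}$ for $j=1,2$.

We claim that $\operatorname{Hom}_R(F,R)_0$ is the space of pairs of linear maps $\varepsilon_j:F_{jd}\to A_j$, $j=1,2$, that commute with $A_1$. Take such a pair and $u\in U$. The map $D(c)=\varepsilon_1(cu)$ on $S_{d-1}$ satisfies $(xc')D(ym)=(yc')D(xm)$ for all $c'\in S_{d-1}$. So $\nabla D=0$, and $D(c)=c\,\varepsilon(u)$ for a unique $\varepsilon(u)\in W$. The resulting map $U\otimes R(-1)\to R$ kills the relations of $F$ in degree $d$. By cancellation it also kills those in degree $d-1$. This proves the claim.

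We therefore have a linear isomorphism $\operatorname{Hom}_R(F,R)_0\cong\operatorname{Hom}_{R'}(F',R')_0$, written $\varepsilon\mapsto\varepsilon'$.

The open set on which $\varepsilon:U\to W$ is bijective is nonempty. Indeed, send the basis dual to $(\partial f/\partial x_i)$ to the basis $(x_i)$. This kills the relations of $F$, by Euler's identity $\sum_ix_i\partial_i\partial_kf=(d-1)\partial_kf$. The same holds for $\varepsilon'$, so we can choose $\varepsilon$ such that both are bijective.

Put $\lambda_x(c)=\psi(cu')$, where $u'\in U'\subset M'_1$ is determined by $\varepsilon'(u')=x$. This is a 1-section because $\psi$ commutes with $A_1$. Its image in $R$ sends $c$ to $\varepsilon'(cu')=\overline{xc}$. ∎

## 4. Modules with no socle in low degree

Tensor products of $R$-modules are taken over $R$. To multiply sections we need cancellation in such products, but repeated tensoring can lower the degree of the socle. We prevent this by adjoining free generators at each step.

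**Definition.** An $R$-module $Q$ has *level $r$* if
$$H^i(Q)_w=0\quad\text{whenever }i\ge0\text{ and }w<\sigma-\max\{r,\ i(d-2)\}.$$

Level $r$ implies level $r+1$, and $R$ has level $0$. Since $\sigma\ge3d+3$, a module of level $3$ has no socle in degrees $<3d$. It also satisfies the hypothesis of Lemma 2.1 with $w=2d$.

Put $L=W\otimes S_{d-1}$ and $K_0=(U\otimes R(-1))\oplus (L^*\otimes R)$. Define
$$\alpha:K_1\to K_0,\quad v\mapsto\big(v|_J,\ (x\otimes c\mapsto c\,v(x))\big),\qquad P=\operatorname{coker}\alpha.$$
Like $M$, the module $P$ surjects onto $F$.

The ring $R$ is Artinian Gorenstein. So it is self-injective, and $\operatorname{Hom}_R(V,R)_0\cong(V_\sigma)^*$ for every module $V$. For each $Q$ we can therefore choose a map
$$\iota_Q:Q\otimes K_1\to E_Q$$
that is bijective in degree $\sigma$, where $E_Q$ is a direct sum of copies of $R$. Define
$$TQ=\operatorname{coker}\big((1\otimes\alpha,\iota_Q):Q\otimes K_1\to(Q\otimes K_0)\oplus E_Q\big).$$
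There is an exact sequence
$$E_Q\to TQ\to Q\otimes P\to0.\tag{4.1}$$

**Lemma 4.1.** *Let $Q$ have level $r$.*

(a) *$Q\otimes P$ has level $r+1$. In particular, $P$ has level $1$.*

(b) *If $r\in\{1,2\}$, then $\iota_Q$ is injective in degrees $\le\sigma$, the module $TQ$ has level $r$, and $E_Q\to TQ$ is injective in degrees $\le3d$.*

*Proof.* We first prove a criterion. Let $C$ be the cokernel of a map $Q\otimes K_1\to B$, where $B$ is a sum of copies of $Q$, $Q(-1)$ and $R$. Suppose that the map is injective in degrees $\le\sigma-r'+1$, with $r'\ge r$. Then $C$ has level $r'$.

To see this, let $w<\sigma-\max\{r',i(d-2)\}$. The map is injective in degrees $\le w+2$, so there is an exact sequence
$$H^i(B)_w\to H^i(C)_w\to H^{i+1}(Q\otimes K_1)_{w+1}=W^*\otimes H^{i+1}(Q)_{w-(d-2)}.$$
Both outer terms vanish because $Q$ has level $r$.

(a) An element of degree $w$ in the kernel of $1\otimes\alpha$ has components in $Q_{w-d+1}$ that are killed by $S_{d-1}$. By cancellation, $1\otimes\alpha$ is injective in degrees $\le\sigma-r$. Apply the criterion with $r'=r+1$.

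(b) The kernel of $\iota_Q$ vanishes in degree $\sigma$. If it were nonzero in a lower degree, it would contain a nonzero socle element of degree $\le\sigma-1$. Then $Q$ would have socle in a degree $\le\sigma-d<\sigma-2$, which is impossible. So $\iota_Q$ is injective in degrees $\le\sigma$, and the criterion applies with $r'=r$.

Finally, the kernel of $E_Q\to TQ$ is $\iota_Q(\ker(1\otimes\alpha))$. It vanishes in degrees $\le\sigma-r$, and $\sigma-r\ge3d$. ∎

**Lemma 4.2.** *Let $Q$ have level $2$. Let $\nu:Q\otimes P\to Y\otimes P$ be induced by maps $\nu_i:Q\otimes K_i\to Y\otimes K_i$, $i=0,1$, of degree $d$ that commute with $1\otimes\alpha$. Then $\nu$ lifts to a map $TQ\to TY$ of degree $d$.*

*Proof.* The kernel of $\iota_Q$ lies in degrees $>\sigma$, so $\iota_Y\nu_1$ kills it. Since $E_Y$ is injective, $\iota_Y\nu_1=\nu_E\iota_Q$ for some $\nu_E:E_Q\to E_Y$ of degree $d$. The map $\nu_0\oplus\nu_E$ induces the lift. ∎

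## 5. Lifting and multiplying sections

**Lemma 5.1.** *Let $E\to\widetilde Q\to Q\to0$ be exact, where $E=R^{\oplus a}$ and the first map is injective in degrees $\le3d$. Then every $k$-section $s$ of $Q$ lifts to a $k$-section of $\widetilde Q$.*

*Proof.* This is clear for $k=d$, so let $k<d$. Choose a linear lift $\tilde s:S'_{d-k}\to\widetilde Q_d$. For $x,y\in W'$, $m\in S'_{d-k-1}$ and $c\in S'_{d-1}$, put
$$\beta_{xy}(m;c)=(xc)\,\tilde s(ym)-(yc)\,\tilde s(xm).$$
This lies in $E_{2d}=(R'_{2d})^{\oplus a}$, so we can compute over $R'$. For $z\in W'$ and $c'\in S'_{d-1}$, the definition gives
$$(zc')\beta_{xy}(m;c)=(zc)\beta_{xy}(m;c'),\qquad\sum_{\rm cyc}(zc')\beta_{xy}(m;c)=0,\qquad\sum_{\rm cyc}\beta_{xy}(zn;c)=0.$$
These identities hold in $\widetilde Q$ in degrees $\le3d$, hence in $E$.

By the first identity, cancellation and Lemma 2.2(a), we have $\beta_{xy}(m;c)=c\,\theta_{xy}(m)$, where $\theta$ has values in $(R'_{d+1})^{\oplus a}$. By the other two identities and cancellation, $\theta$ satisfies (2.3). Lemma 2.2(b) gives $\theta=\nabla D$ with $D:S'_{d-k}\to(R'_d)^{\oplus a}=E_d$. By (2.1), $\tilde s-D$ is a $k$-section. ∎

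**Corollary 5.2.** *Proposition 3.2 holds with $P$ in place of $M$.*

*Proof.* Let $\widetilde P$ be the cokernel of the combined map
$$K_1\to (U\otimes R(-1))\oplus (G^*\otimes R)\oplus (L^*\otimes R).$$
It maps onto $M$ and onto $P$, compatibly with their maps to $F$. The sequence $L^*\otimes R\to\widetilde P\to M\to0$ is exact.

Its first map is injective in degrees $\le3d$, because $K_1\to G^*\otimes R$ is. Indeed, suppose $v\in(K_1)_w$ kills $S_d$, with $w\le3d$. For $x,y\in W$ we get $x^{d-1}v(x)=0$, and then $x^dv(y)=x\,v(x^{d-1}y)=0$. The powers $x^d$ span $S_d$ and $w+1\le\sigma$, so $v=0$ by cancellation.

Now lift the $\lambda_x$ to $\widetilde P$ for $x$ in a basis of $W'$, extend linearly, and project to $P$. ∎

From now on, $\lambda_x$ denotes this section of $P$.

**Lemma 5.3.** *Let $Q$ have level $2$. Let $s$ be a $k$-section of $Q$ with $k<d$, and let $\lambda$ be a $1$-section of $P$. There is a unique $(k+1)$-section $s*\lambda$ of $Q\otimes P$ such that*
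$$(s*\lambda)(cc')=s(c)\otimes\lambda(c')\qquad(c\in S'_{d-k},\ c'\in S'_{d-1}).\tag{5.1}$$

*Proof.* The module $V=Q\otimes P$ has level $3$. Uniqueness follows by cancellation.

Consider the map $S'_{d-k}\otimes S'_{2d-1}\to V_{3d}$ given by $c\otimes n\mapsto s(c)\otimes\lambda(n)$. For $x,y\in W'$ and $c_1,c_2\in S'_{d-1}$, moving the scalar $\overline{yc_1}$ across the tensor product gives
$$s(xm)\otimes\lambda(yc_1c_2)=s(xymc_1)\otimes\lambda(c_2).$$
This is symmetric in $x,y$. By (2.1), the map factors through a linear map $h_3:S'_{3d-k-1}\to V_{3d}$. Since $J'_d$ acts as zero, $h_3$ kills $J'_{3d-k-1}=S'_{d-k}\,J'_d\,S'_{d-1}$.

For $b\in S'_d$ we have $b\,(s(c)\otimes\lambda(c'))=h_3(bcc')$. An element of $V_{2d}$ killed by $A_1$ is zero. So there is a linear map $h_2:S'_{2d-k-1}\to V_{2d}$, which kills $J'_{2d-k-1}$, with
$$h_2(cc')=s(c)\otimes\lambda(c'),\qquad b\,h_2(n)=h_3(bn).$$

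Fix $e\in S'_{d-k-1}$. The formula $D(\bar b)=h_2(be)$ defines a map $D:A_1\to V_{2d}$. For $a_1,a_2\in A_1$, the element $a_1D(a_2)$ depends only on the product $a_1a_2\in A_2$.

Now regard $D$ as a map on the *unprimed* space $S_d$. For $x,y\in W$ and $c,m\in S_{d-1}$ we obtain $(xc)D(ym)=(yc)D(xm)$ in $V_{3d}$. Cancellation gives $\nabla D=0$. By Lemma 2.1, $D$ is multiplication by a unique element of $V_d$, which we call $(s*\lambda)(e)$.

Then $b\,(s*\lambda)(e)=h_2(be)$ for all $b\in S'_d$. So $s*\lambda$ is a section, and it satisfies (5.1). ∎

The product is bilinear. By (5.1) and cancellation, it also has the following property:

**(5.2)** If a map $Q\to R$ sends $s$ to the section $b\in S'_k$, then its tensor product with $P\to F\xrightarrow{\varepsilon}R$ sends $s*\lambda_x$ to the section $bx$.

## 6. Proof of Theorem A

### Multiplying $d$ sections

Put $Q_1=P$ and $Q_{k+1}=TQ_k$. These modules have level $1$. By (4.1) they come with projections $Q_k\to F^{\otimes k}$.

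For $k\le d-1$, we define $k$-sections $s_\xi$ of $Q_k$ that depend linearly on $\xi\in W'^{\otimes k}$. Start with $s_x=\lambda_x$. Let $s_{\xi\otimes x}$ be a lift of $s_\xi*\lambda_x$, chosen on a basis by Lemma 5.1.

For $\xi\in W'^{\otimes(d-1)}$ and $x\in W'$, the $d$-section $s_\xi*\lambda_x$ is an element
$$\tilde t(\xi,x)\in(Q_{d-1}\otimes P)_d.$$
Let $t(\xi,x)\in(F^{\otimes d})_d=U^{\otimes d}$ be its image. Write $\xi x\in S'_d$ for the image of $\xi\otimes x$ under multiplication. By (5.2),
$$\varepsilon^{\otimes d}\big(t(\xi,x)\big)=\overline{\xi x}.\tag{6.1}$$

### Splitting off the last factor

**Proposition 6.1.** *For every nonzero $x\in W'$ there is a nonzero $u\in U$ such that $t(\xi,x)\in U^{\otimes(d-1)}\otimes u$ for all $\xi$.*

*Proof.* By cancellation we can choose $x_1=x,x_2,\dots,x_d\in W'$ whose product is nonzero in $A_1$.

Let $\xi$ run over a basis of $W'^{\otimes(d-1)}$. Put
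$$Y_0=\bigoplus_\xi Q_{d-1}\otimes P,\qquad Y_k=TY_{k-1}.$$
All $Y_k$ have level $2$, and they project to $\bigoplus_\xi F^{\otimes(d+k)}$. Write $\tilde t=(\tilde t(\xi,x))_\xi\in Y_0$ and $t=(t(\xi,x))_\xi$. Let $\tau$ exchange the factors $d$ and $d+1$ of $F^{\otimes(d+k)}$.

Put $Z_0=R$. For $k=1,\dots,d$ we construct:

- a module $Z_k$ of level $1$, with a map $\pi_k:Z_k\to F^{\otimes k}$;
- a $k$-section $z_k$ of $Z_k$ whose image under $\varepsilon^{\otimes k}\pi_k$ is $x_1\cdots x_k$;
- a map $\mu_k:Z_k\to Y_k$ of degree $d$, with $\mu_k\circ z_k=0$, which covers the map
$$F^{\otimes k}\to\bigoplus_\xi F^{\otimes(d+k)},\qquad q\mapsto(1-\tau)(t\otimes q).\tag{6.2}$$

*Step 1.* We first construct a $k$-section $z$ of $Z_{k-1}\otimes P$ and a map $\nu:Z_{k-1}\otimes P\to Y_{k-1}\otimes P$ with the last two properties. The target of $\nu$ has level $3$. So to prove $\nu\circ z=0$, it suffices to show that $A_1$ kills the values of $\nu\circ z$.

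For $k=1$, take $z=\lambda_x$ and $\nu(q)=(1-\tau)(\tilde t\otimes q)$. Here $\tau$ exchanges the two displayed copies of $P$ in $Y_0\otimes P=\bigoplus Q_{d-1}\otimes P\otimes P$. For $y\in W'$ and $c,c'\in S'_{d-1}$, the $\xi$-component of $(yc)\,\nu(\lambda_x(c'))$ is
$$s_\xi(y)\otimes\big(\lambda_x(c)\otimes\lambda_x(c')-\lambda_x(c')\otimes\lambda_x(c)\big).$$
This vanishes, because both terms in the bracket equal $(\lambda_x*\lambda_x)(cc')$.

For $k>1$, take $z=z_{k-1}*\lambda_{x_k}$ and $\nu=\mu_{k-1}\otimes1$. By (5.1),
$$\nu(z(cc'))=\mu_{k-1}(z_{k-1}(c))\otimes\lambda_{x_k}(c')=0.$$
The products $cc'$ span $S'_{2d-k}$, so again $\nu\circ z=0$.

In both cases $\nu$ covers (6.2). The image of $z$ in $R$ is $x_1\cdots x_k$, by Corollary 5.2 and (5.2).

*Step 2.* The map $\nu$ satisfies the hypothesis of Lemma 4.2. For $k=1$ this holds because $K_0$ and $K_1$ are free. For $k>1$, take $\nu_i=\mu_{k-1}\otimes1$. So $\nu$ lifts to a map $\nu^+:TZ_{k-1}\to Y_k$. By Lemma 5.1, $z$ lifts to a $k$-section $z^+$ of $TZ_{k-1}$.

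Write $E=E_{Y_{k-1}}=R^{\oplus a}$. It embeds in $Y_k$ in degrees $\le3d$. By Step 1, the map $\rho=\nu^+\circ z^+$ sends $S'_{d-k}$ into $E_{2d}=(R'_{2d})^{\oplus a}$.

For $b\in S'_d$, the element $b\rho(c)\in E_{3d}$ depends only on $bc$. Cancellation and Lemma 2.1, applied over $R'$, give
$$\rho(c)=c\,\rho_0\qquad\text{for some }\rho_0\in(R'_{d+k})^{\oplus a}.$$
For $k=d$ this statement is trivial.

Write $\rho_0=\sum_{l=1}^{\ell}b_le_l$ with $b_l\in S'_k$ and $e_l\in(R'_d)^{\oplus a}=E_d$. Define
$$Z_k=TZ_{k-1}\oplus R^{\oplus\ell},\qquad z_k=(z^+,b_1,\dots,b_\ell),\qquad\mu_k(q,r_1,\dots,r_\ell)=\nu^+(q)-\sum_lr_le_l.$$
Let $\pi_k$ be the natural projection on $TZ_{k-1}$ and zero on $R^{\oplus\ell}$. Then $Z_k$ has level $1$, and $\mu_k\circ z_k=0$. The map $\mu_k$ covers (6.2), because the projection of $Y_k$ kills $E$. This completes the construction.

*Step 3.* Put $t'=\pi_d(z_d)\in U^{\otimes d}$. It is nonzero, because its image in $A_1$ is $\overline{x_1\cdots x_d}$. The equation $\mu_d(z_d)=0$, together with (3.4), gives
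$$(1-\tau)\big(t(\xi,x)\otimes t'\big)=0\quad\text{in }U^{\otimes2d},\ \text{ for all }\xi.$$
Choose a linear functional on the last $d-1$ factors that contracts $t'$ to a nonzero vector $u\in U$. Then $t(\xi,x)\otimes u$ is symmetric in its last two factors. Hence $t(\xi,x)\in U^{\otimes(d-1)}\otimes u$. ∎

### End of the proof

Identify $U$ with $W$ by $\varepsilon$. Then $\varepsilon^{\otimes d}$ becomes the multiplication map $W^{\otimes d}\to R_d$. Consider the linear map
$$W'\to\operatorname{Hom}\big(W'^{\otimes(d-1)},W^{\otimes(d-1)}\big)\otimes W,\qquad x\mapsto t(\,\cdot\,,x).$$
It is injective, by (6.1) and cancellation. By Proposition 6.1, its image consists of tensors of rank at most one. The elements of such a linear space have a common left factor or a common right factor.

A common right factor $u$ would give $R_d=uR_{d-1}$, by (6.1). This is impossible, because
$$\dim R_d-\dim R_{d-1}=\binom{N+d-2}{d}-N(N-1)>0.$$
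Indeed, for $N\ge6$ the binomial coefficient is at least $\binom{N+1}{3}>N(N-1)$. For $N=4,5$ our hypothesis forces $d\ge7$, and the binomial coefficient is at least $36$.

So there is a common left factor. That is, $t(\xi,x)=\Gamma(\xi)\otimes g(x)$ for a linear map $\Gamma$ and an isomorphism $g:W'\to W$.

Use $g$ to identify $S'$ with $S$. Let $\Phi:S_d\to R_d$ be the primed quotient map $S'_d\to A_1$ under this identification. By (6.1), for each $c\in S_{d-1}$ there is $r_c\in R_{d-1}$ such that $\Phi(xc)=x\,r_c$ for all $x\in W$. Hence $\nabla\Phi=0$. By Lemma 2.1, $\Phi$ is a scalar multiple of the unprimed quotient map. The scalar is nonzero, and after rescaling $g$ it is $1$.

Thus $g(J'_d)=J_d$, and $g$ induces $\varphi$ in degree $d$. By cancellation, $J_{d-1}=\{c\in S_{d-1}:Wc\subset J_d\}$, and likewise for $J'$. Therefore $g(J')=J$. By multiplicativity, $g$ also induces $\varphi$ in degrees $2d$ and $3d$.

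Finally, two forms of the same degree with the same Jacobian ideal differ by an invertible linear substitution [D, Proposition 1.1]. So $X_f$ and $X_{f'}$ are projectively equivalent. ∎

## 7. The Torelli theorems

**Proof of Theorem B.** Write $N=md$, so that $\sigma=m(d-2)d$. Since $N\ge4$, the four excluded pairs are exactly those with $m(d-2)\le3$. In all other cases $\sigma\ge4d\ge3d+3$.

(1) The infinitesimal variation of Hodge structure of $X_f$ consists of the graded space $\mathcal H=\bigoplus H^{p,q}_{\rm prim}(X_f)$, together with the space of endomorphisms of $\mathcal H$ given by the differential of the period map.

By Griffiths [G] and Carlson–Griffiths [CaG], there are isomorphisms
$$H^{N-2-q,q}_{\rm prim}(X_f)\cong R_{(q+1)d-N}.$$
After suitable rescaling, they identify these endomorphisms with the multiplications by elements of $R_d$. Since $d\mid N$, we have $\mathcal H\cong\bigoplus_jR_{jd}$.

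Hence $R_d$ acts faithfully, and the graded subalgebra of $\operatorname{End}\mathcal H$ that it generates is $\bigoplus_jR_{jd}$. An isomorphism of infinitesimal variations therefore induces an isomorphism of these graded algebras. Theorem A applies.

(2) We use the standard argument, as in [V3, §1.1]. Let $\mathcal U\subset S_d$ be the space of forms defining smooth hypersurfaces. By Cattani–Deligne–Kaplan [CDK], the set of pairs in $\mathcal U\times\mathcal U$ with isomorphic primitive rational Hodge structures is a countable union of irreducible closed subvarieties $\mathcal Z_i$.

Suppose that $\mathcal Z_i$ dominates the first factor. Let $(f,f')$ be a smooth point of $\mathcal Z_i$ at which the first projection is a submersion. By Baire's theorem, on a small ball in $\mathcal Z_i$ around this point there is a single flat rational isomorphism that preserves the Hodge filtrations.

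Differentiating shows that this isomorphism carries the image of the differential of the period map at $f$ into the corresponding image at $f'$. Both images have dimension $\dim R_d$, so they are equal. By (1), $X_f$ and $X_{f'}$ are projectively equivalent.

The moduli space of smooth hypersurfaces is separated, so projective equivalence holds at every point of $\mathcal Z_i$. A very general $f$ lies outside the projections of the non-dominant $\mathcal Z_i$. This proves (2). ∎

**Proof of Corollary C.** (1) For $d\nmid N$ and $(d,N)\ne(3,4)$, this is the theorem of Donagi, Cox–Green and Lin–Zhang, stated in [LZ, Theorem 1.2]. For $d\mid N$, Theorem B leaves four pairs. The pairs $(4,4)$, $(3,6)$ and $(5,5)$ are treated in [PS], [V1] and [V2] respectively. Only $(3,9)$ remains.

(2) Lin and Zhang complete the proof of this statement for $d\nmid N$. For $N=md$ with $m\ge2$ and $(d,N)\ne(3,6)$, they show that the rational generic Torelli theorem implies the statement for all smooth hypersurfaces; see [LZ, §1.3, following Question 1.6]. Theorem B(2) supplies that hypothesis whenever $(d,N)\ne(3,9)$. ∎
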